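\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\prf}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\al}{\alpha}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The rate of mixing of the Weil-Petersson geodesic flow\footnote{2020 Mathematics Subject Classification Primary: 37D40, 32G15; Secondary: 37A25.}}
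\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Weil-Petersson geodesic flow mixes at a polynomial rate on every moduli space of hyperbolic surfaces. Correlations of H\"older observables are $O(t^{-8+\epsilon})$ for every $\epsilon>0$. In complex dimension at least two, no exponent larger than $8$ is valid for all H\"older classes. The proof combines a shadowing lemma for random piecewise geodesics with a large deviation bound for excursions to the strata, obtained by Fenchel-Nielsen twisting. As an application, almost every geodesic becomes dense at a polynomial rate.
\end{abstract}

\section{Introduction}

Hyperbolic surfaces of genus $g$ with $n$ punctures are parameterized by an orbifold $\caM_{g,n}$ of complex dimension $3g-3+n$. Two of its geodesic flows have been studied closely. The Teichm\"uller flow is exponentially mixing \cite{AGY}. The Weil-Petersson (WP) metric is negatively curved and has finite volume, but it is incomplete. Near the boundary some sectional curvatures tend to $-\infty$ and, except in complex dimension one, others tend to zero. The WP geodesic flow $\phi_t$ is defined almost everywhere on the unit tangent bundle $S\caM_{g,n}$ and preserves the Liouville probability measure $m$.

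Pollicott, Weiss and Wolpert constructed a dense WP geodesic for $\caM_{1,1}$ and $\caM_{0,4}$ \cite{PWW}, and Brock, Masur and Minsky did so for all moduli spaces \cite{BMM}. Burns, Masur and Wilkinson proved that the flow is ergodic and Bernoulli \cite{BMW}, and asked for the rate of decay of
\[
\Cor_t(f,h)=\int (f\circ\phi_t)\,h\,dm-\int f\,dm\int h\,dm .
\]
Burns, Masur, Matheus and Wilkinson proved exponential decay in complex dimension one \cite{BMMW2}. In higher dimension they showed that a rate $t^{-\gamma}$ for $C^1$ observables requires $\gamma\le10$, and asked whether the flow is polynomially mixing at all \cite{BMMW1}; see also \cite{GM}. To our knowledge no rate has been established in these cases.

Our main result, Theorem \ref{main}, answers this question and identifies the exponent. For all $(g,n)$ with $3g-3+n\ge1$, all $0<\vartheta\le1$ and all $\epsilon>0$,
\[
|\Cor_t(f,h)|\le C\,t^{-8+\epsilon}\,\|f\|_{C^\vartheta}\|h\|_{C^\vartheta},\qquad t\ge1 .
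\]
Here the norm is the supremum plus the H\"older constant for the Sasaki metric. More precisely, fix $A\ge2$ and consider observables bounded by $1$ with Lipschitz constant at most $t^A$. When $3g-3+n\ge2$, their largest correlation at time $t$ is $t^{-8+o(1)}$. The lower bound is the example of \cite{BMMW1}; the upper bound is new.

The proof has two parts. In Section 3 we show that, outside a set of measure $t^{-8+\epsilon}$, a geodesic of length $t$ stays away from the strata most of the time. A single slow excursion accounts for the exponent. The difficulty is to exclude relays of shorter excursions, along which we have no useful hyperbolicity. We do so by twisting about each curve as it becomes short. In Section 4 we bend a geodesic through a small random angle and show that the chord of the resulting piecewise geodesic is almost Liouville distributed. This gives an almost decreasing $L^2$ energy, and we show that it cannot stall above the level $t^{-8+\epsilon}$.

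Comparing piecewise geodesics with their chords is the method of \cite{PWW}; here the comparison is made for measures. Replacing a flow by a Markov approximation is an idea of Chernov \cite{Ch}, and our treatment of high frequencies is a form of the non-integrability argument of Dolgopyat and Liverani \cite{Do,Li}. Complexification as a source of derivative bounds comes from \cite{McM,BMW}. Controlling the derivative of non positive curvature by its square root is a device of Gerber and Wilkinson \cite{GW}. Approximate Clairaut relations appear in Wolpert's work and in \cite{BMW}. We use neither Pesin theory nor the ergodicity of the flow.

We do not remove the factor $t^\epsilon$. For a single H\"older class $C^\vartheta$ we show only that the best exponent lies in $[8,8+2\vartheta]$.

\section{Preliminaries}

Put $k=3g-3+n$ and $d=2k$. Let $\caT$ be the Teichm\"uller space, with complex structure $J$. We work on the finite manifold cover $\caM=\caT/\Gamma$ of $\caM_{g,n}$ used in \cite{BMW}; observables lift to it. Constants $c,C>0$ depend only on $(g,n)$ and on parameters declared fixed. A tangent vector $V$ is a harmonic Beltrami differential $\mu_V$ on a surface $X$. We write $|V|$ for its WP norm and $\|V\|_1,\|V\|_\infty$ for the $L^1$ and supremum norms of $\mu_V$. We put $\caR_VE=-R(E,V)V$, a non negative operator. The geodesic with initial tangent $v$ is $\gamma_v$.

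Fix a small $\ell_0$ and call a simple closed curve $\al$ {\it short} if $\ell_\al<\ell_0$. Short curves are disjoint, so there are at most $k$. Set $\rho_0=(2\pi\ell_0)^{1/2}$ and
\begin{gather*}
\rho_\al=(2\pi\ell_\al)^{1/2},\qquad \rho=\min(\rho_0,\min_\al\rho_\al),\qquad \nu_\al=\grad\rho_\al,\\
\eta_\al(V)=\langle V,\nu_\al\rangle+i\langle V,J\nu_\al\rangle,\qquad q_\al(V)=|\eta_\al(V)| .
\end{gather*}
We use the following known facts.

\begin{theorem}\label{bk}
Let $\al,\beta$ be short.

{\rm(i)} $\caT$ is geodesically convex and $CAT(0)$ {\rm\cite{Wlcbms}}. The sectional curvature is at most $-c\rho^{14k}$ {\rm\cite{Wlvan}}. The injectivity radius of $\caM$ is at least $c\rho^C$ {\rm\cite{BMW}}.

{\rm(ii)} $\eta_\al(\nu_\beta)=\delta_{\al\beta}+O(\rho_\al^3\rho_\beta^3)$ and $\nabla_V\nu_\al=3\rho_\al^{-1}\langle V,J\nu_\al\rangle J\nu_\al+O(\rho_\al^3|V|)$ {\rm\cite{Wlbhv}}.

{\rm(iii)} $\|V\|_\infty\le C(|V|+\max_\al q_\al(V)/\rho_\al)$ and $\|\nu_\al\|_1\le C\rho_\al$. For $E=\nu_\al$ or $J\nu_\al$ we have $\langle\caR_VE,E\rangle\le C(q_\al(V)^2\rho_\al^{-2}+\rho_\al^2|V|^2)$. These are the collar and curvature expansions of {\rm\cite{Wlcurv}}.

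{\rm(iv)} $\Hess\ell_\al(V,V)$ is at least $d\ell_\al(JV)^2/\ell_\al$, and at least $c\int_Xe^{-2d(\al,\cdot)}|\mu_V|^2dA$ {\rm\cite{Wlbhv}}. All geodesic-lengths are convex.
\end{theorem}

By (ii), $\rho$ is $2$-Lipschitz. Wolpert's formula for the volume in Fenchel-Nielsen coordinates gives $m\{\rho\le\varrho\}\asymp\varrho^4$ for small $\varrho$. Hence
\begin{gather}
m\{\rho_\al\le\varrho,\ q_\al\le\varrho'\mbox{ for some short }\al\}\le C\varrho^4\varrho'^2,\label{vol}\\
m\{v:\ \min_{[0,S]}\rho\circ\gamma_v\le\varrho\}\le C(1+S/\varrho)\varrho^4 .\label{hit}
\end{gather}
The second bound holds because such a geodesic spends time $\varrho$ in $\{\rho\le3\varrho\}$. Also by (ii),
\begin{equation}\label{deta}
|\nabla_V\eta_\al(V')|\le C\big(q_\al(V)q_\al(V')/\rho_\al+\rho_\al^3|V||V'|\big),
\end{equation}
and along a unit-speed geodesic, with $q_\al$ evaluated on the tangent,
\begin{equation}\label{ode}
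|\dot\rho_\al|\le q_\al,\qquad|\dot q_\al|\le C\rho_\al^3,\qquad(\rho_\al^2)''\ge2q_\al^2-C\rho_\al^4 .
\end{equation}

The WP connection has bounded geometry relative to the supremum norm.

\begin{lemma}\label{bg}
For tangent vectors at a point, and $\beta$ short,
\begin{gather*}
|R(V,V')E|\le C\|V\|_\infty\|V'\|_\infty|E|,\qquad \caR_V\le C\|V\|_\infty^2,\\
|\langle(\nabla_YR)(E,V)V,E\rangle|\le C\|Y\|_\infty\|V\|_\infty|E|\,\langle\caR_VE,E\rangle^{1/2},\\
|\nabla^3\ell_\beta^2(V_1,V_2,V_3)|\le C\|V_1\|_\infty\|V_2\|_\infty\|V_3\|_\infty .
\end{gather*}
\end{lemma}
\prf Let $\mathcal H$ be the space of harmonic Beltrami differentials on $X$, lifted to $\mathbb H$, with the supremum norm. For $\mu,\mu'\in\mathcal H$ of norm at most $1/2$, let $F$ be the quasiconformal map fixing $0,1,\infty$ with dilatation $\mu(z)$ on $\mathbb H$ and $\overline{\mu'(\bar z)}$ on the lower half plane. Put
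\[
(\mathsf IV)(z)=\frac{12}{\pi}(\Im z)^2\int_{\mathbb H}\frac{F_z(\zeta)^2F_z(\bar z)^2}{(F(\zeta)-F(\bar z))^4}\,\mu_V(\zeta)\,d^2\zeta .
\]
For $\mu=\mu'=0$ this is the harmonic projection $\mathsf I_0$. For $\mu=\mu'$, a change of variable shows that $\int_X(\mathsf IV)\overline{\mu_{V'}}\,dA$ is the WP Hermitian pairing at the point $\mu$ of the Bers chart. The Christoffel symbols of this chart vanish at $0$ \cite{Ah}.

We have $|F_z(\zeta)||\Im\zeta|\le C\operatorname{dist}(F(\zeta),F(\mathbb R))$. Indeed affine maps reduce the claim to $\zeta=\pm i$, and by interior elliptic estimates the maps $F$ form a precompact family in $C^1_{loc}(\mathbb C-\mathbb R)$. Taking $F(\zeta)$ as the variable of integration now gives $\|\mathsf IV\|_\infty\le C\|V\|_\infty$. So $\mathsf I_0\mathsf I$ is a bounded holomorphic function of $(\mu,\overline{\mu'})$, with values in the operators on $\mathcal H$, equal to the identity at the origin. By the Cauchy estimates it has a bounded inverse on a ball of uniform radius. On a slightly smaller ball the Christoffel symbols, the curvature endomorphism and their derivatives are uniformly bounded multilinear maps of $\mathcal H$.

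Consequently the $4$-tensor $R$ is bounded by the $L^1$ norm of one argument times the supremum norms of the others, and likewise for its coordinate derivatives. By the symmetries of $R$, any of the four arguments may take the $L^1$ norm. Complete the $\nu_\al$ to a complex basis $e_i$ by an orthonormal basis of their orthogonal complement. Put $c_i=\rho_\al$ for $e_i=\nu_\al$ and $c_i=1$ otherwise. By (ii) and (iii) the basis is almost orthonormal, $\|e_i\|_1\le Cc_i$ and $\|e_i\|_\infty\le C/c_i$. Given two basis vectors, let the one with smaller $c_i$ take the $L^1$ norm. This shows that any two of the four arguments may instead take the WP norm, and proves the first line.

For the second line put $\psi(h)=-\langle R(E,V)V,E\rangle$, evaluated at the point $hY$ of the chart, for real $|h|\le c/\|Y\|_\infty$. Then $0\le\psi\le C\|V\|_\infty^2|E|^2$ and $|\psi''|\le C\|Y\|_\infty^2\|V\|_\infty^2|E|^2$. Taylor's formula and $\psi\ge0$ give $|\psi'(0)|\le C\|Y\|_\infty\|V\|_\infty|E|\psi(0)^{1/2}$.

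Finally, the squared trace of the $F$-conjugate of the deck transformation for $\beta$ is holomorphic in $(\mu,\overline{\mu'})$, and bounded by compactness. For $\mu=\mu'$, $\ell_\beta^2$ is a smooth function of it. The Cauchy estimates give the third line. \eop

For short $\beta$ let $K=K_\beta=J\grad(\ell_\beta^2/2)$. This is a multiple of the Fenchel-Nielsen twist field. Its flow is Hamiltonian, so it preserves volume, and it preserves $\ell_\beta$. We have $|K|\asymp\rho_\beta^3$.

\begin{lemma}\label{kill}
$|\langle\nabla_VK,V\rangle|\le Ce^{-1/\ell_\beta}|V|^2$.
\end{lemma}
\prf Write $\ell=\ell_\beta$ and $\mu=\mu_V$, in Fermi coordinates along $\beta$. Wolf's formulas \cite[Theorem 1.1]{Wf} are $\dot\ell=\int_\beta\Re\mu$ and
\[
\ddot\ell=\int_\beta-2(\Delta_X-2)^{-1}|\mu|^2+\iint_{\beta\times\beta}\Im\mu(p)\,\frac{\cosh(d(p,p')-\ell/2)}{2\sinh(\ell/2)}\,\Im\mu(p').
\]
(They are stated for closed surfaces. In the Bers chart both sides depend only on the lift of $\mu$ to the annular cover of $\beta$, continuously under bounded locally uniform convergence. The punctured case therefore follows by pinching.) The Laurent expansion on the collar \cite[\S3]{Wlcurv} gives $\mu=a_0+O(e^{-2/\ell}|V|)$ on $\beta$, with $a_0$ constant and $|a_0|\le C\ell^{-1/2}|V|$. The kernel has integral one in each variable. Hence
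\[
\Hess(\ell^2/2)(V,V)=\ell\int_\beta-2(\Delta_X-2)^{-1}|\mu|^2+\ell^2|a_0|^2+O(e^{-1/\ell}|V|^2).
\]
The main terms are unchanged by $V\mapsto JV$. Apply this to $V+JV$ to bound $\Hess(\ell^2/2)(V,JV)=-\langle\nabla_VK,V\rangle$. \eop

{\bf Distortion along spheres.} Fix $x\in\caT$. Let $u=u_x$ be the distance from $x$, and put $N=\grad u$, $U=U_x=\nabla N$ and $\caR=\caR_N$. Let $\Theta(x,z)=\Theta(z,x)$ be the volume density in polar coordinates at $x$. If the segment $[x,z]$ has initial tangent $v$ and length $s$, then
\begin{equation}\label{polar}
dm(v)\,ds=\mbox{const}\cdot\Theta(x,z)^{-1}\,dx\,dz .
\end{equation}
We have $U\ge0$ and $\nabla_NU+U^2=\caR$. By Lemma \ref{bg} and comparison, $\|U\|\le C/\min(u,\varrho)$ at any point where $\|N\|_\infty\le C/\varrho$ on the preceding segment of length $\min(u,c\varrho)$. For a normal Jacobi field $E$ vanishing at $x$, the ratio $|E|/u$ is non decreasing, and $e=|E'|^2+\langle\caR E,E\rangle$ equals $\frac12(|E|^2)''$. Integrating once and twice gives
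\begin{equation}\label{energy}
\int_0^s\big(s-u+\|U(s)\|^{-1}\big)\,e\,du\le\tfrac32|E(s)|^2 .
\end{equation}

\begin{lemma}\label{dist}
Let $Y$ be a normal Jacobi field vanishing at $x$. Let $Z$ be the quadratic form $\nabla_YU$ on $N^\perp$, and put $\mathsf b=\|Y\|_\infty\|N\|_\infty+\|Y'\|_\infty$. Then $(Y\log\Theta)(s)=\int_0^s\operatorname{tr}Z\,du$ and
\[
\|Z(s)\|^2\le C\int_0^s\frac{(u/s)^2\,\mathsf b^2}{s-u+\|U(s)\|^{-1}}\,du .
\]
If $\|U\|\le C/\min(u,\varrho)$ on $(0,s]$, then $\int_0^s\|Z\|^2\le C\log(2+s/\varrho)\int_0^s\mathsf b^2$.
\end{lemma}
\prf The first formula is the derivative of $N\log\Theta=\operatorname{tr}U$. Let $E$ be as above with $|E(s)|=1$. Differentiate the Riccati equation along $Y$, using $[Y,N]=0$ and $E'=UE$, to get
\[
\frac{d}{du}\langle ZE,E\rangle=\langle(\nabla_Y\caR)E,E\rangle+2\langle R(N,Y)E',E\rangle .
\]
The first term on the right is $-\langle(\nabla_YR)(E,N)N,E\rangle-2\langle R(E,Y')N,E\rangle$. Apply Lemma \ref{bg}, and Cauchy-Schwarz for the non negative form $-\langle R(E,\cdot)\cdot,E\rangle$. The right side is then at most $C\mathsf b|E|\sqrt e$. Since $\langle ZE,E\rangle\to0$ as $u\to0$, Cauchy-Schwarz and (\ref{energy}) give the bound for $Z(s)$. Fubini's theorem gives the last bound. \eop

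\section{Twisting and excursions to the strata}

Fix $0<\epsilon<1/100$ and put $\epsilon'=\epsilon(\epsilon/8k)^k$. Let $S$ be large and $\lambda=\log S$. We write $\lessapprox$ for inequality up to a fixed power of $\lambda$, and $o(1)$ refers to $S\to\infty$. The goal is Proposition \ref{ld}. A unit vector, or a time along a geodesic, is {\it calm} if $q_\al\le\lambda\rho_\al^2$ for every short $\al$. We first show that calm times are typical, and that at a calm time near the strata some curve is repelled.

\begin{lemma}\label{calm}
Along a complete geodesic, the times in $[0,S]$ at which some short curve has $q_\al>\max(\lambda\rho_\al^2,S^{-2})$ have measure $O(S/\sqrt\lambda)$.
\end{lemma}
\prf Call such a time fast for $\al$. Let $s_0$ be fast, $q_0=q_\al(s_0)$ and $I=\{|s-s_0|\le cq_0^{-1/2}\}$ with $c$ small. By (\ref{ode}), on $I$ we have $\rho_\al\le3c\sqrt{q_0}$ and $q_0/2\le q_\al\le2q_0$. So $\al$ is short on $I$ and $(\rho_\al^2)''\ge q_0^2/4$. At fast times of $I$ we have $\rho_\al^2\le2q_0/\lambda$, so these fill a proportion $O(\lambda^{-1/2})$ of $I$. The intervals $I$ lie in $[-S,2S]$. Take a subcover of multiplicity two and sum over $\al$, using that at most $k$ curves are short at once. \eop

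\begin{lemma}\label{push}
If $v$ is calm and $\rho\le S^{-\epsilon}$, then some curve $\beta$ has $\rho_\beta\le S^{-\epsilon'}$ and $\Hess\ell_\beta(v,v)\gtrapprox\rho_\beta^{4+\epsilon}$.
\end{lemma}
\prf List the $\rho_\al$ of the short curves in increasing order $\rho_{(1)},\rho_{(2)},\dots$ and append $\rho_0$. Take the first $i$ with $\rho_{(i+1)}\ge\rho_{(i)}^{\epsilon/8k}$. It exists and $\rho_{(i)}\le S^{-\epsilon'}$. Call the first $i$ curves deep.

By (iii), $\|v\|_\infty\le C\lambda$. The part of $X$ with injectivity radius below $\lambda^{-3}$ has area $O(\lambda^{-3})$, so it carries $o(1)$ of $\int|\mu_v|^2$. Any other point reaches some deep curve $\beta$ by crossing thick parts, collars of short curves that are not deep, and half the collar of $\beta$. Its distance to $\beta$ is at most
\[
C\log\lambda+\log(1/\ell_\beta)+2\sum_{j>i}\log(1/\ell_{(j)}).
\]
By (iv), some deep $\beta$ has $\Hess\ell_\beta(v,v)\gtrapprox\ell_\beta^2\rho_{(i+1)}^{8k}\ge\ell_\beta^2\rho_\beta^\epsilon$. \eop

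{\bf Dormant curves.} Take parameters
\[
S^{\epsilon'}\le W\le S^2,\qquad\lambda^8W^5\le\Omega\le S^{20},\qquad W^4\le w\le S^{20},
\]
put $\rho^\circ=(\lambda^2W)^{-1}$, and fix $\kappa\ge1$. For a set $\caO$ of curves put $\rho_*=\min(\rho^\circ,\min_{\al\notin\caO}\rho_\al)$. A segment $[x,z]$ of length $s\le\kappa W$, together with $\caO$, is {\it $\kappa$-controlled} if
\[
\rho_\al\le\kappa\rho^\circ\ \mbox{ and }\ q_\al\le\kappa\lambda\rho_\al^2\ \mbox{ at $x$ for all }\al\in\caO,\qquad\int_0^s\rho_*^{-4}\le\kappa\Omega .
\]
The curves of $\caO$ are {\it dormant}. By (\ref{deta}) and (\ref{ode}), along the segment a dormant $\rho_\al$ changes by a factor $1+o(1)$, and $\eta_\al(N)$ changes by $O(\rho_\al^2)$. The {\it weight} of a curve $\al\notin\caO$ is $\int_0^s\rho_\al^{-4}$. For $K=K_\beta$ put
\[
\caL=\langle N,K\rangle,\qquad\mathsf a=-\langle\nabla_NK,K\rangle=-\tfrac12N|K|^2 .
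\]
Dormant curves may be extremely short. The point of the next lemma is that they do not affect the distortion.

\begin{lemma}\label{twist}
Let $[x,z]$ be $\kappa$-controlled with $s\ge1/(2\lambda)$. Let $\beta\notin\caO$ be short at $z$, and let $z_\theta$ be the orbit of $z$ under $K_\beta$. For $|\theta|\le\theta_0:=\lambda^{-C}(W\Omega)^{-1/2}$, the segment $[x,z_\theta]$ is $2\kappa$-controlled. The density $\Theta(x,z_\theta)$ and each weight of size at least $w/\kappa$ change by a factor at most $2$, and $\mathsf a(z_\theta)$ changes by $O(W^{-4/3})$.
\end{lemma}
\prf We argue by continuity in $\theta$. It suffices to assume $2\kappa$-control and to show that it improves to $(1+o(1))\kappa$-control. Since $\rho_*$ is Lipschitz, $\rho_*\ge c\Omega^{-1/3}$. By (iii), $\|N\|_\infty\le C/\rho_*$, and so $\|U\|\le C/\min(u,\rho_*)$.

Let $Y$ be the normal Jacobi field vanishing at $x$ whose terminal value is the normal part of $K$. Then $|Y|\le1$ and $|Y'|\le C/\rho_*$. For its energy density $e$, (\ref{energy}) gives $\int\sqrt e\lessapprox1$. For $\al\in\caO$ put $y_0=\eta_\al(Y)$ and $y_1=\eta_\al(Y')$. By (iii) and Cauchy-Schwarz for $\caR$, we have $|\eta_\al(\caR Y)|\le C\lambda\rho_\al\sqrt e$. With (\ref{deta}) this gives
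\[
|\dot y_0-y_1|\le C(\lambda\rho_\al|y_0|+\rho_\al^3),\qquad|\dot y_1|\le C\lambda\rho_\al\sqrt e .
\]
Thus the oscillation of $y_1$ is $\lessapprox\rho_\al$. Also $y_0(0)=0$, $|y_0(s)|\le C\lambda\rho_\al^2$ by (ii), and $\lambda\rho_\al s=o(1)$. The first inequality then bounds the mean of $y_1$ by $O(\lambda^2\rho_\al^2)+o(1)\max|y_1|$. Hence
\[
|y_1|\lessapprox\rho_\al,\qquad|y_0|\lessapprox W\rho_\al .
\]
By (iii), $\|Y\|_\infty\lessapprox\rho_*^{-1}$ and $\|Y'\|_\infty\lessapprox\rho_*^{-2}$. Lemma \ref{dist} gives $|Y\log\Theta|\lessapprox(W\Omega)^{1/2}$. The radial part of $K$ contributes at most $\operatorname{tr}U\le C\Omega^{1/3}$. This proves the claim for $\Theta$.

By convexity each point of the segment moves by at most $\theta_0=o(\Omega^{-1/3})$. So the length, the integral of $\rho_*^{-4}$ and the large weights change by factors $1+o(1)$. For $\al\in\caO$, Cartan's formula and (\ref{deta}) give
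\[
\Big|\frac{d}{d\theta}\int_{[x,z_\theta]}\eta_\al\Big|=\Big|\eta_\al(K)+\int_0^sd\eta_\al(Y,N)\,du\Big|\lessapprox\rho_\al^3+sW\rho_\al^2 .
\]
Since $\theta_0\le W^{-3}$, the mean of $\eta_\al(N)$ changes by $o(\rho_\al^2)$. Its value at $x$ therefore changes by $O(\rho_\al^2)$. This closes the continuity argument.

Finally $\mathsf a=-\Hess(\ell_\beta^2/2)(N,\grad\ell_\beta^2/2)$. The Hessian is bounded by (ii), and $\|K\|_\infty\le C$. Lemma \ref{bg} gives $|K\mathsf a|\le C(\|N\|_\infty+\|U\|)\le C\Omega^{1/3}$, and $\theta_0\Omega^{1/3}\le W^{-4/3}$. \eop

Let $\caB(j,\kappa)\subset S\caM$ be the set of initial tangents of $\kappa$-controlled segments having at least $j$ curves of weight at least $w/\kappa$.

\begin{lemma}\label{sparse}
For $j\ge1$,\quad $m(\caB(j+k,\kappa))\lessapprox W^{3/2}\Omega^{1/2}w^{-1}\,m(\caB(j,4\kappa))$.
\end{lemma}
\prf Consider a segment with $j+k$ such heavy curves. For each, the set $I_\al=\{\rho_\al\le2/\lambda\}$ is an interval. Since $W\lambda^4=o(w)$, it carries almost all the weight and contains a time with $\rho_\al<1/\lambda$. Let $\beta$ be the heavy curve whose interval starts last, at time $s'$. At least $j$ of the other intervals have ended by then. So $s'\ge1/(2\lambda)$, and every initial subsegment of length at least $s'$ has $j$ curves of weight at least $w/2\kappa$.

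We claim that $|\caL|\le C/w$ on $I_\beta$. By Lemma \ref{kill}, $\caL$ varies by $O(We^{-c\lambda^2})$ there. So we may assume that $|\caL|\ge L:=\frac12\max|\caL|$ throughout. By (iv), $\ell=\ell_\beta$ satisfies $\ddot\ell\ge L^2\ell^{-3}$. With $\ell_1$ its minimum on $I_\beta$, we get $\dot\ell^2\ge L^2(\ell_1^{-2}-\ell^{-2})$, and hence $\int_{I_\beta}\ell^{-2}\le\pi/L$. The integral is at least $cw$, and the claim follows.

As $\rho_\beta$ descends from $2/\lambda$ to $1/\lambda$, the function $|K|^2$ drops by at least $c\lambda^{-6}$. For given $x,\caO,\beta$, let $\mathcal E$ be the set of $z\in\caT$ satisfying the following. The segment $[x,z]$ is $2\kappa$-controlled, has length at least $1/(2\lambda)$, and has $j$ curves of weight at least $w/2\kappa$. At $z$,
\[
\rho_\beta\le2/\lambda,\qquad\mathsf a\ge c\lambda^{-6}/W,\qquad|\caL|\le C/w .
\]
We have shown that $\int\mathsf a\,1_{\mathcal E}\gtrapprox1$ along our segment. By (\ref{polar}),
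\[
m(\caB(j+k,\kappa))\lessapprox\int_{\caM}dx\sum_{\caO,\beta}\int_{\mathcal E}\frac{\mathsf a\,dz}{\Theta(x,z)} .
\]

Average the inner integral over the flow of $K_\beta$ for $|\theta|\le\theta_0/2$. Suppose the orbit arc centered at $z'$ meets $\mathcal E$. By Lemma \ref{twist}, $\Theta$ and $\mathsf a$ vary by bounded factors on the arc, and the initial tangent of $[x,z']$ lies in $\caB(j,4\kappa)$. By Lemma \ref{kill}, on the arc
\[
K\caL=\langle UK,K\rangle+\langle N,\nabla_KK\rangle\ge\mathsf a-Ce^{-c\lambda^2}\ge\mathsf a/2 .
\]
Hence $\int\mathsf a\,1_{\mathcal E}\,d\theta\le C/w$. The inner integral is thus at most $C(w\theta_0)^{-1}\int dz'/\Theta(x,z')$, taken over these centers. There are at most $2^k$ choices of $\caO$ at $x$ and $k$ choices of $\beta$ at $z'$. A second use of (\ref{polar}) gives the bound $CW(w\theta_0)^{-1}m(\caB(j,4\kappa))$. \eop

A {\it piece} of a geodesic is a time interval of length at most $W$ that starts at a calm time. Its dormant curves are those with $\rho_\al\le\rho^\circ$ at the start.

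\begin{lemma}\label{pieces}
Given $W$, outside a set of measure $O(S^{-10})$ the following holds. In every interval of $[0,S]$ of length at most $W$, the calm times are covered by $O(1)$ pieces contained in the interval. On each of them $\rho_*\ge cW^{-11/6}$, and $O(1)$ curves have weight at least $W^{4.5}$.
\end{lemma}
\prf By (\ref{hit}) we may assume $\rho\ge S^{-4}$ on $[0,S]$. Say that a piece has level $w_0\ge W^{4.5}$ if $\int\rho_\al^{-4}1_{\rho_\al<\rho^\circ}\le w_0$ for every non dormant $\al$. Every piece has level $S^{17}$. Only $O(W)$ curves reach $\rho^\circ$ during a piece, since each stays short for a definite time. So a piece of level $w_0$ is $1$-controlled with $\Omega=CWw_0$.

Take $w=w_0^{0.95}$. The factor in Lemma \ref{sparse} is then $CW^2w_0^{-0.45}\le CW^{-1/40}$. Iterating, $m(\caB(j,2))\le S^{-30}$ for some fixed $j$. If an orbit is in $\caB(j,1)$ because of a piece, it stays in $\caB(j,2)$ for time $S^{-17}$. So, outside a set of measure $O(S^{-12})$, every piece of level $w_0$ has fewer than $j$ curves of weight at least $w$.

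Cut such a piece at the times when one of these curves, or a dormant curve, crosses the value $\rho^\circ$. By convexity there are $O(1)$ cuts. Restart each resulting interval at its first calm time. In a new piece, each of the curves used for cutting is either dormant or stays above $\rho^\circ$. The new pieces therefore have level $\max(w_0^{0.95},W^{4.5})$. After $O(1)$ steps the level is $W^{4.5}$. Then $\int\rho_*^{-4}\le CW^{5.5}$, which gives the bound for $\rho_*$. One more application of the preceding paragraph bounds the number of heavy curves. \eop

\begin{proposition}\label{ld}
Let $S$ be large and $S^\epsilon\le\tau\le S^{1/2}$. Outside a set of initial tangents of measure $S^{-8+25\epsilon}$, at least $99\%$ of the times $s\in[0,S]$ satisfy $\rho\ge\tau^{-1.9}$ on $[s-\tau,s+\tau]$.
\end{proposition}
\prf Put $\varrho_0=S^{-1+3\epsilon}$. Let $\mathcal Z$ be the set of vectors for which some curve has $\rho_\al\le\varrho_0$ and $q_\al\le\lambda\varrho_0^2$. By (\ref{vol}), $m(\mathcal Z)\lessapprox S^{-8+24\epsilon}$. Discard the orbits that spend more than $S/200$ of their time in $\mathcal Z$. Discard also the exceptions to Lemma \ref{pieces} for the $O(\lambda)$ values of $W$ used below. By Lemma \ref{calm}, all but $o(S)$ of the times outside $\mathcal Z$ are calm, and at these times $\rho>\varrho_0$.

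We bound the calm times with $\varrho_0<\rho\le S^{-\epsilon}$. At each, Lemma \ref{push} provides a curve $\beta$, with $\varrho\le\rho_\beta\le2\varrho$ for a dyadic $\varrho\in[\varrho_0/2,S^{-\epsilon'}]$. Fix $\varrho$. At the times belonging to one curve, $|\dot\ell_\beta|\le C\lambda\varrho^3$ and $\ddot\ell_\beta\gtrapprox\varrho^{4+\epsilon}$. Since $\dot\ell_\beta$ is increasing, these times have measure $\lessapprox\varrho^{-1-\epsilon}$.

To count the curves take $W=\varrho^{-20/19}$. The curve $\beta$ is not dormant in a piece containing the given time. By (\ref{ode}), $\rho_\beta\le4\varrho$ for a further time $(\lambda^2\varrho)^{-1}$. So either $\beta$ is short at the end of the piece, or its weight is $\gtrapprox\varrho^{-5}=W^{4.75}$. By Lemma \ref{pieces} there are $O(1+S/W)$ curves in all. The total time is
\[
\lessapprox\sum_\varrho\big(\varrho^{-1-\epsilon}+S\varrho^{1/19-\epsilon}\big),
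\]
which is smaller than $S$ by a positive power of $S$.

Finally apply Lemma \ref{pieces} with $W=\lambda\tau$. A calm time with $\rho>S^{-\epsilon}$ lies in a piece without dormant curves. On that piece $\rho\ge cW^{-11/6}\ge\tau^{-1.9}$. The times within $\tau$ of the end points of the pieces have measure $O(S/\lambda)$. \eop

\section{Piecewise-geodesics and random chords}

Now $t$ is the large parameter and $\lambda=\log t$. A quantity is {\it negligible} if it is smaller than every power of $1/t$. A {\it scale} is a number $\tau$ between a fixed positive power of $t$ and $t$. A unit vector $v$ is {\it $\tau$-regular} if along $\gamma_v$:
\begin{enumerate}
\item[(R1)] $\rho\ge\tau^{-1/14k}$ on at least half of $[0,\tau]$;
\item[(R2)] $\int_0^\tau\rho^{-4}(s+\tau^{-3})^{-1}ds\le\tau^8$;
\item[(R3)] $\rho\ge t^{-4}$ on $[0,2t]$.
\end{enumerate}

\begin{lemma}\label{reg}
Fix $\epsilon>0$. The vectors that are not $\tau$-regular have measure $O(\tau^{-8+\epsilon})$. Suppose $\tau\le t^{1/4}$ and $t^{1/2}\le S\le t$. Then, for $v$ outside a set of measure $O(S^{-8+\epsilon})$, both $\pm\phi_av$ are $\tau$-regular for at least half of the $a\in[S/4,3S/4]$.
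\end{lemma}
\prf We use Proposition \ref{ld} with a sufficiently small value of its exponent. Condition (R3) is handled by (\ref{hit}), applied on $[-2t,3t]$. Given (R3), the integral in (R2) has mean $\lessapprox1$, so Markov's inequality applies. For (R1) use the proposition with length $\tau$ and scale $\tau^{1/28k}$.

For the second claim use it with length $S$, at the scales $\tau$ and $\tau^{1/28k}$. The first gives (R2) in both directions outside $1\%$ of $[0,S]$. By Fubini's theorem, the second gives (R1) in both directions outside a further $4\%$. \eop

\begin{lemma}\label{near}
Let $v$ be $\tau$-regular with base point $z$, and let $y=\gamma_v(b)$ with $2\tau\le b\le2t$. On the ball $B(z,\tau^{-5})$,
\[
c/\tau\le U_y|_{N^\perp}\le C\tau^2,\qquad|\nabla U_y|\le C\tau^4,\qquad|\nabla\log\Theta(y,\cdot)|\lessapprox\tau^5 .
\]
The geodesics from $y$ to points of the ball make negligible angles at $y$.
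\end{lemma}
\prf By (R2), $\rho(z)\ge c\tau^{-2}$, $\int_0^\tau\rho^{-4}\le2\tau^9$, and $\rho\ge c\tau^{-3}$ on $[0,\tau]$. For $z'$ in the ball, parameterize $[z',y]$ to arrive at $y$ at time $b$. By convexity it stays within $3\tau^{-5}$ of $\gamma_v$. So up to time $\tau$ the values of $\rho$ on the two geodesics are comparable.

Let $Y$ be a normal Jacobi field along $[z',y]$, vanishing at $y$ and of norm one at $z'$. Then $|Y|$ is convex and decreasing. By (R1) and (i), $|Y|''\ge c|Y|/\tau$ at half of the times in $[0,\tau]$. Cut $[0,\tau]$ into $\lfloor\sqrt\tau\rfloor$ equal intervals. In at least a third of them a quarter of the times are of this kind, and across each such interval $|Y|$ drops by a factor $1+c$. So $|Y|\le e^{-c\sqrt\tau}$ after time $\tau$, and convexity gives $U_y\ge c/\tau$ at $z'$.

Integrating along $[z,z']$, we see that the two geodesics are negligibly close after time $\tau$ and make a negligible angle at $y$. By (R3), $\rho\ge t^{-4}/2$ on both. Since $\|V\|_\infty\le C|V|/\rho$, we have $\|U_y\|\le C/\min(u_y,\rho)$. The function $\mathsf b$ of Lemma \ref{dist} is thus at most $C\rho^{-2}$ before time $\tau$ and negligible afterwards. That lemma and (R2) give $\|Z(z')\|\le C\tau^4$. They also show that $Z$ contributes negligibly after time $\tau$, and hence $|Y\log\Theta|\lessapprox(\tau\cdot\tau^9)^{1/2}$. The remaining derivatives are $\nabla_NU=\caR-U^2$, $(\nabla_YU)N=-U^2Y$ and $N\log\Theta=\operatorname{tr}U$. All are $O(\tau^4)$. \eop

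{\bf Bending of geodesics.} Let $m_r$ be the distribution of a pair $(v,v')$, where $v$ has distribution $m$ and $v'$ is uniform in the cap of angular radius $r$ about $v$ in its fiber. This measure is symmetric. Let $\caG$ be the set of pairs for which $-v$ and $v'$ are $\tau$-regular. For $a,b\in[2\tau,2t]$ put $x=\gamma_v(-a)$ and $y=\gamma_{v'}(b)$. The chord $[x,y]$ has initial tangent $\xi$ and length $L=a+b-\Delta$.

\begin{proposition}\label{chord}
Let $t$ be large and $r\le\tau^{-7}$. On $\caG$, the vectors $\xi$ and $\phi_L\xi$ make negligible angles with $\phi_{-a}v$ and $\phi_bv'$, and
\[
c\tau^{-2}|v-v'|^2\le\Delta\le C\tau r^2 .
\]
For fixed $a$, the image of $m_r|_{\caG}\times db$ under $(v,v',b)\mapsto(\xi,L)$ is at most $(1+r\tau^{6.5})\,m\times dL$.
\end{proposition}
\prf Let $z$ be the base point of $v$ and put $D=u_x+u_y$. Then $\grad D(z)=v-v'$ and $\Delta=D(z)-\min D$. Lemma \ref{near} applies to both $x$ and $y$.

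The angle at $z$ is obtuse, so the projection $z_1$ of $z$ to the chord is an interior point. Along $[z,z_1]$ the functions $u_x,u_y$ are convex with vanishing derivative at $z_1$. Their derivatives therefore lie in $[-r,0]$, and the segment is almost tangent to the spheres about $x$. Hence $D''\ge c/\tau$ within the ball, while $D'$ increases by at most $r$. It follows that $d(z,z_1)\le C\tau r$ and $\Delta\le C\tau r^2$. The lower bound for $\Delta$ follows from $\Hess D\le C\tau^2$, by a step along $-\grad D$. The point $z_0$ of the chord at distance $a$ from $x$ is within $C\tau r$ of $z$. Lemma \ref{near} now gives the claim about angles.

Let $\Sigma$ be the sphere of radius $a$ about $x$, and let $\omega_r$ be the volume of the cap. Use invariance of $m$, and polar coordinates at $x$ and at $z$. With the same constant as in (\ref{polar}), the measure $m_r\times db$ becomes
\[
\mbox{const}\cdot\frac{1_{\angle(v,v')\le r}}{\omega_r\,\Theta(x,z)\Theta(z,y)}\,dx\,dy\,dz,\qquad z\in\Sigma .
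\]
Fix $x,y$ and integrate over those $z$ that come from $\caG$. All of them are within $C\tau r$ of $z_0$. Replacing $z$ by $z_0$ in the densities therefore costs a factor $1+O(\lambda^Cr\tau^6)$.

Let $H\ge c/\tau$ be the restriction of $U_x+U_y$ to $N^\perp$ at $z_0$. In normal coordinates at $z_0$, the relevant part of $\Sigma$ is a graph over $\zeta\in N^\perp$, of height $O(\tau^2|\zeta|^2)$ and area element $1+O(r\tau^3)$. Since $\grad D(z_0)=0$, Taylor's formula gives
\[
|v-v'|=|H\zeta|+O(\tau^4|\zeta|^2)=(1+O(r\tau^6))|H\zeta| .
\]
So the set of these $z$ has area at most $(1+O(r\tau^6))\,\omega_r/\det H$. Finally, the Wronskian of the Jacobi tensors vanishing at $x$ and at $y$ is constant. Evaluating its determinant at $y$ and at $z_0$ gives
\begin{equation}\label{wr}
\Theta(x,y)=\Theta(x,z_0)\,\Theta(z_0,y)\det H .
\end{equation}
The integral over $z$ is thus at most $(1+r\tau^{6.5})/\Theta(x,y)$. Compare with (\ref{polar}). \eop

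Write $\Phi_sF=F\circ\phi_s$. Let $\caA_r$ average over caps of radius $r$, and let $\Pi$ average over whole fibers. From here on, norms and inner products of functions refer to $m$, and $\|\cdot\|$ is the $L^2$ norm.

\begin{lemma}\label{poin}
{\rm(a)} $\|F-\Pi F\|_1\le Cr^{-1}\int|F(v)-F(v')|\,dm_r$.

{\rm(b)} If $H=\Pi H$ has mean zero, then $\|H\|_1\le C\int_0^1\|\Phi_sH-\Pi\Phi_sH\|_1\,ds$.
\end{lemma}
\prf (a) Join two independent uniform points of a fiber by a great circle arc, and cut it into $\lceil\pi/r\rceil$ equal parts. The end points of each part have a rotation invariant distribution that is bounded by a constant times the cap distribution.

(b) The map $v\mapsto-v$ fixes $\Pi\Phi_sH$ and exchanges $\Phi_{\pm s}H$. So $\mathsf d=\int_0^2\|\Phi_sH-H\|_1ds$ is bounded by a multiple of the right side. At any point, a definite fraction of the directions satisfy $\langle v,\nu_\al\rangle\ge c$ for all $\al$ with $\rho_\al\le\rho_0/2$. By (ii) there is a small $s_0$ such that their geodesics lie in a fixed compact connected set $\mathcal K\subset\caM$ during $[s_0,2s_0]$. By invariance of $m$, for every constant $c_0$,
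\[
\|H-c_0\|_1\le C\mathsf d+C\|H-c_0\|_{L^1(\mathcal K)} .
\]
Cover $\mathcal K$ by finitely many small balls $B$. By (\ref{polar}), $\iint_{B\times B}|H(x)-H(z)|\le C\mathsf d$. Chaining the balls gives a $c_0$ with $\|H-c_0\|_{L^1(\mathcal K)}\le C\mathsf d$. Since $H$ has mean zero, $|c_0|\le\|H-c_0\|_1$. \eop

\subsection*{Main considerations}

Fix $A>0$ and a small $\epsilon>0$. Let $f,h$ have mean zero, be bounded by $1$, and have Lipschitz constants at most $t^A$. Put
\[
T=t^{1-\epsilon},\qquad\mathsf E=T^{-8+\epsilon},\qquad\delta=t^{-A-20},\qquad\caA=\caA_\delta .
\]

{\bf Inserting an average.} Let $h'$ be bounded by a constant and Lipschitz on the fibers, with Lipschitz constant at most a fixed power of $t$. We claim that for $r\le2\delta$ and $a,b\in[2T,t]$,
\begin{equation}\label{markov}
\langle\Phi_a\caA_r\Phi_bf,h'\rangle=\langle\Phi_{a+b}f,h'\rangle+O(\mathsf E).
\end{equation}
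The left side is $\int f(\phi_bv')h'(\phi_{-a}v)\,dm_r$. Average the forward time over $[b,b+\delta]$ and apply Proposition \ref{chord} at scale $T$. On $\caG$ the integrand becomes $f(\phi_{a+b}\xi)h'(\xi)+O(t^{-20})$. The distribution of $\xi$ on $\caG$ is at most $(1+O(t^{-13}))m$, and by Lemma \ref{reg} it has mass $1-O(\mathsf E)$. It therefore differs from $m$ by $O(\mathsf E)$ in total variation. This proves (\ref{markov}).

The kernel of $\caA^2$ decreases with the angle, so $\caA^2$ is an average of operators $\caA_r$ with $r\le2\delta$. By (\ref{markov}),
\begin{equation}\label{split}
\Cor_t(f,h)=\langle\caA\Phi_{t/2}f,\caA\Phi_{-t/2}h\rangle+O(\mathsf E).
\end{equation}
We will show that $\|\caA\Phi_{t/2}f\|^2\lessapprox t^\epsilon\mathsf E$. The same bound for $h$ follows by the symmetry $v\mapsto-v$.

Let $\chi$ be an even Schwartz function whose Fourier transform is $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $f^{(\Lambda)}=\int\Lambda\chi(\Lambda s)\Phi_sf\,ds$. Up to a uniform error $O(t^{-10})$, $f$ is the sum of $f^{(1)}$ and of $O(\lambda)$ differences $f^{(\Lambda)}-f^{(\Lambda/2)}$ with $\Lambda=2,4,\dots$. From now on $f$ denotes one of these terms, with $\Lambda=1$ for the first. It is bounded by $C$ and has mean zero. By linearity it satisfies (\ref{markov}) for $3T\le b\le t/2$. Along each orbit its frequencies are at most $2\Lambda$ in absolute value, and at least $\Lambda/2$ if $\Lambda\ge2$.

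{\bf An almost decreasing energy.} Put
\[
p_s=\caA\Phi_sf,\qquad p'_s=\caA^2\Phi_sf,\qquad M(s)=\|p_s\|^2 .
\]
The functions $p_s,p'_s$ are $C/\delta$-Lipschitz on the fibers. By (\ref{markov}), $\langle\Phi_ap_b,p'_{a+b}\rangle=M(a+b)+O(\mathsf E)$. Since $\|p'_s\|^2\le M(s)$, for $a\ge2T$, $b\ge3T$ and $a+b\le t/2$ we get
\begin{equation}\label{mono}
\|\Phi_ap_b-p'_{a+b}\|^2\le M(b)-M(a+b)+C\mathsf E .
\end{equation}

Suppose, for a contradiction, that $t$ is large and $M(t/2)\ge t^\epsilon\mathsf E$. Then $t^\epsilon\mathsf E/2\le M\le C$ on $[3T,t/2-2T]$. This interval contains $ct^\epsilon$ consecutive blocks of length $30T$. Across one of them, $M$ drops by a factor at most $1+C\lambda t^{-\epsilon}$. By (\ref{mono}), $M$ is constant up to such a factor at the times of the block that are at least $2T$ from its ends.

Shift the index of $p,p'$ so that this block starts at $-4T$, and divide $f$ by $\|p_0\|$. Then $\|p_s\|=1+o(1)$ on $[-T,20T]$, and
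\begin{equation}\label{stall}
\|\Phi_ap_b-p'_{a+b}\|\le t^{-\epsilon/3}\qquad\mbox{for }a\ge2T\mbox{ and }b,\,a+b\in[-T,20T].
\end{equation}
Also $p_s^2$ and $p_s'^2$ are uniformly bounded by $Ct^{-\epsilon}/\mathsf E$. For each $v$, the function $s\mapsto p'_s(v)$ has the same frequency restrictions as $f$. Convolving with a reproducing kernel gives $\|\partial_s^jp'_s\|\le C\Lambda^j$ for $j\le2$ and $s\in[3T,19T]$. Put $S=16T$ and define functions on $S\caM$ by
\[
P=\Big(\int_{-2}^2p_s^2\,ds\Big)^{1/2},\qquad Q=\Big(\int_{-1}^1p_{S+s}'^2\,ds\Big)^{1/2}.
\]
Then $\|P\|\le3$ and $\|Q\|^2=2+o(1)$. We obtain incompatible lower and upper bounds for $\|Q\|_1$.

{\bf The lower bound.} Take a scale $\sigma=t^{\epsilon_0}$, with $\epsilon_0>0$ to be chosen. For $|L-S|\le1$, (\ref{stall}) shows that $Q\le\Phi_LP$ up to an error $o(1)$ in $L^2$. So $\langle Q,\Phi_LP\rangle\ge1$. The exceptional set in the second part of Lemma \ref{reg} contributes $O(t^{-\epsilon})$ to this product. Hence there is an $a\in[S/4,3S/4]$ with
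\[
\int_{|L-S|\le1}\ \int_{\pm\phi_a\xi\ \sigma\text{-regular}}Q(\xi)P(\phi_L\xi)\,dm(\xi)\,dL\ge\frac12 .
\]

Let $x,z_0,y$ be the points of $\gamma_\xi$ at times $0,a,L$. Take $r=\sigma^{-C}\le\sigma^{-7}$ so small that balls of radius $2r$ centered in $B(z_0,r)$ embed in $\caM$. By (\ref{wr}) and Lemma \ref{near}, for all $z,z'\in B(z_0,r)$,
\[
\Theta(x,y)^{-1}\le C\sigma^d\,\Theta(x,z)^{-1}\Theta(z',y)^{-1}.
\]
Up to negligible errors, $Q(\xi)$ is the value of $Q$ on the initial tangent of $[x,z]$, and $P(\phi_L\xi)$ is the value of $P$ on the terminal tangent of $[z',y]$. Use (\ref{polar}) and average over $z,z'$. Then integrate in $x$ and $y$ first, in polar coordinates at $z$ and $z'$. The results are bounded by
\[
\hat Q(z)=\int_{|s-a|\le2}\Pi\Phi_{-s}Q(z)\,ds,\qquad\hat P(z')=\int_{|s-S+a|\le2}\Pi\Phi_sP(z')\,ds .
\]
Since $z'$ ranges over an embedded ball about $z$, the remaining integral is at most $C\|\hat Q\|_1\|\hat P\|_1$. Thus $1\le C\sigma^dr^{-2d}\|Q\|_1\|P\|_1$. {\bf Conclusion:} $\|Q\|_1\ge\sigma^{-C_0}$, where $C_0$ depends only on $(g,n)$.

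{\bf The upper bound.} Take the scale $\tau=t^{\epsilon/100}$ and put $r=\tau^{-7}\Lambda^{-1/2}$. Let $a=8T$ and $I=[a-\tau,a+\tau]$, and put $G_b=\Phi_{-a}p'_{a+b}$. By (\ref{stall}), $\|G_b-\Phi_bp_0\|\le\tau^{-30}$ for $b\in I$. Write $\|\cdot\|_{\caG}$ for the $L^2$ norm on $\caG\times I$ with respect to $m_r\times db/\tau$.

By Proposition \ref{chord}, up to negligible errors, $p_0(\phi_bv')=p_0(\phi_L\xi)$ and $p'_L(\xi)=G_{b-\Delta}(v)$. The measure comparison in that proposition, together with (\ref{stall}), gives
\[
\|G_b(v')-G_{b-\Delta}(v)\|_{\caG}\le C\tau^{-30}.
\]
We have $\Delta\Lambda\le C\tau^{-13}$. Writing a dot for $\partial_b$, Taylor's formula yields
\begin{equation}\label{taylor}
G_b(v)-G_b(v')=\Delta\,\dot G_b(v)+\mathsf r,\qquad\|\mathsf r\|_{\caG}\le C\tau^{-26},\qquad\|\Delta\dot G_b(v)\|_{\caG}\le C\tau^{-13}.
\end{equation}

Suppose first that $\Lambda\ge2$. Let $\caG'$ consist of the pairs for which $\pm v,\pm v'$ are all $\tau$-regular and $|v-v'|\ge r/\tau$. This set is symmetric and its complement has measure $O(1/\tau)$. On it, $\Delta\ge c\tau^{-18}/\Lambda$. Let $\psi(b)\ge0$ be a cutoff supported in $I$, equal to $1$ on the middle half, with $\psi,|\dot\psi|\le1$. Multiply (\ref{taylor}) by $\psi\dot G_b(v)$ and integrate over $\caG'\times I$ against $m_r\times db/\tau$. By symmetry and integration by parts, the left side equals
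\[
-\frac14\int\dot\psi\,(G_b(v)-G_b(v'))^2=O(\tau^{-26}).
\]
The term $\mathsf r$ contributes $O(\Lambda\tau^{-26})$. Hence
\[
\int_{\caG'}\int\psi\,\dot G_b(v)^2\,db\,dm_r\le C\Lambda^2\tau^{-7}.
\]
The frequencies of $b\mapsto G_b(v)$ are at least $\Lambda/2$. So this function is the convolution of its derivative with a rapidly decreasing kernel of $L^1$ norm $O(1/\Lambda)$. It follows that $\int_{\caG'}Q(\phi_{-a}v)^2dm_r\le C\tau^{-7}$. Using Cauchy-Schwarz on the complement of $\caG'$, we get $\|Q\|_1\le C\tau^{-1/2}$.

Suppose now that $\Lambda=1$, so that $r=\tau^{-7}$. Let $\tilde G_b$ be $G_b$ truncated at $\pm\tau^{1/4}$; then $\|G_b-\tilde G_b\|_1\le C\tau^{-1/4}$. By Lemma \ref{reg} the complement of $\caG$ has measure $O(\tau^{-7.5})$. With (\ref{taylor}) this gives
\[
\int_{|b-a|\le2}\int|\tilde G_b(v)-\tilde G_b(v')|\,dm_r\,db\le C\tau^{-12}+C\tau^{1/4}\tau^{-7.5}\le Cr\tau^{-1/4}.
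\]
By Lemma \ref{poin}(a), $\int_{|b-a|\le2}\|\Phi_bp_0-\Pi\Phi_bp_0\|_1\,db\le C\tau^{-1/4}$. Choose $b$ with $|b-a|\le1$ at which the integrand is $O(\tau^{-1/4})$, and apply Lemma \ref{poin}(b) to $H=\Pi\Phi_bp_0$. We get $\|p_0\|_1\le C\tau^{-1/4}$. By (\ref{stall}) the same bound holds for $p'_{S+s}$, $|s|\le1$. Now $Q^2\le\sup_s|p'_{S+s}|\int|p'_{S+s}|\,ds$, and the supremum has bounded $L^1$ norm by the bound on $\partial_sp'_s$. {\bf Conclusion:} in both cases $\|Q\|_1\le C\tau^{-1/8}$.

Choosing $\epsilon_0<\epsilon/(800C_0)$ makes the two conclusions contradictory. So $M(t/2)\le t^\epsilon\mathsf E$ for each of the $O(\lambda)$ terms, and (\ref{split}) gives $|\Cor_t(f,h)|\le Ct^{-8+11\epsilon}$.

A function of $C^\vartheta$ norm one is uniformly within $O(t^{-8})$ of a function with Lipschitz constant $t^{8/\vartheta}$, by infimal convolution. Since $\epsilon$ was arbitrary, we have proved the main result.

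\begin{theorem}\label{main}
Let $3g-3+n\ge1$ and $A,\epsilon>0$. There is a constant $C$ such that
\[
|\Cor_t(f,h)|\le C\,t^{-8+\epsilon}
\]
for all $t\ge1$ and all functions $f,h$ on $S\caM_{g,n}$ that are bounded by $1$ and have Lipschitz constants at most $t^A$. For each $0<\vartheta\le1$ there is a constant $C'$ such that, for all $t\ge1$ and $f,h\in C^\vartheta$,
\[
|\Cor_t(f,h)|\le C'\,t^{-8+\epsilon}\,\|f\|_{C^\vartheta}\|h\|_{C^\vartheta}.
\]
\end{theorem}

\section{Optimality and dense geodesics}

The matching lower bound is the example of Burns, Masur, Matheus and Wilkinson \cite{BMMW1}, which we recall.

\begin{proposition}\label{sharp}
Let $3g-3+n\ge2$. For large $t$ there are functions $f,h$, bounded by $1$ and with Lipschitz constants $O(1)$ and $O(t^2)$, such that $|\Cor_t(f,h)|\ge ct^{-8}$. Consequently the exponent in the first statement of Theorem \ref{main} is optimal for $A\ge2$, and the supremum of the exponents valid for $C^\vartheta$ lies in $[8,8+2\vartheta]$.
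\end{proposition}
\prf Let $f\ge0$ be a fixed bump function of compact support. Put $\varrho=c/t$. Let $\psi\ge0$ be a cutoff equal to $1$ near $0$ and supported in $[-1,1]$, and put $h=k^{-1}\sum_\al\psi(\rho_\al/\varrho)\psi(q_\al/\varrho^2)$. The main term of $\nabla\nu_\al$ in (ii) only rotates $\eta_\al$, so $q_\al$ is Lipschitz and $h$ has Lipschitz constant $O(\varrho^{-2})$. Since $d\ge4$, we have $\int h\ge c\varrho^8$. By (\ref{ode}), a geodesic starting in the support of $h$ stays in $\{\rho\le2\varrho\}$ up to time $t$, provided the constant in $\varrho$ is small. So $(f\circ\phi_t)h=0$ and $|\Cor_t(f,h)|=\int f\int h$. Finally $\|h\|_{C^\vartheta}\le Ct^{2\vartheta}$. \eop

We return to the dense geodesics of \cite{PWW,BMM}, now with a rate. Put $D=12g-13+4n$, the dimension of $S\caM_{g,n}$.

\begin{corollary}
For almost every $v$, every compact $\mathcal K\subset S\caM_{g,n}$ and all large $T$, the orbit segment $\{\phi_sv:0\le s\le T\}$ passes within $T^{-1/(3D)}$ of every point of $\mathcal K$.
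\end{corollary}
\prf For dyadic $\delta$ put $V=\delta^D$, and cover $\mathcal K$ by $O(1/V)$ balls of radius $\delta$. Each supports a function $0\le f\le1$ with $\int f\asymp V$ and Lipschitz constant $O(1/\delta)$. We always have $|\Cor_s(f,f)|\le CV$. For $s\ge V^{-1/7}$, Theorem \ref{main} with $A=7$ gives $|\Cor_s(f,f)|\le Cs^{-7}$. So $\int_0^\infty|\Cor_s(f,f)|\,ds\le CV^{6/7}$. By Chebyshev's inequality, the orbits that miss some ball up to time $T$ have measure at most $CV^{-15/7}/T$. For $T=V^{-5/2}$ this is summable over $\delta$. Apply the Borel-Cantelli lemma to an exhaustion by compact sets. \eop

\end{document}
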